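\documentclass{article}
\title{\bf Anosov actions of irreducible lattices with rank one factors are affine}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb,a4wide}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Aff}{{\rm Aff}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\bH}{{\bf H}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\lien}{{\mathfrak n}}
\newcommand{\pf}{\noindent\underline{Proof:} }
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Open Question}
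\begin{document}
\maketitle

\begin{abstract}
Anosov actions of higher rank lattices on nilmanifolds are expected to be affine in suitable smooth coordinates. The theorem of Brown, Rodriguez Hertz and Wang in this direction excludes the lattices whose ambient group has a factor of rank one, such as the Hilbert modular groups. We settle the problem for irreducible lattices of this kind. We first show that the topological half of their theorem is false for $\SL_2(\Z[\sqrt2])$. We then prove that, nevertheless, every $C^\infty$ Anosov action on an infra-nilmanifold of an irreducible lattice in a product of at least two non-compact simple linear Lie groups is $C^\infty$ conjugate to an affine action. No invariant measure is assumed.

\medskip
\noindent{\bf Keywords:} Anosov action, Irreducible lattice, Infra-nilmanifold, Affine map\\
{\bf MSC 2020:} 37C85, 37D20, 22E40
\end{abstract}

\section{Introduction}

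The rigidity theory of Anosov actions of lattices goes back to the work of S.~Hurder (\cite{hu}) and of A.~Katok, J.~Lewis and R.~Zimmer (\cite{kl,klz}) in the nineties. An action is called Anosov if at least one element acts as an Anosov diffeomorphism. One of the aims of the Zimmer program (see \cite[Section 7]{fi}) is to show that such actions of higher rank lattices are smoothly conjugate to affine ones.

For nilmanifolds, G.~Margulis and N.~Qian (\cite{mq}) obtained a topological conjugacy in the presence of a fully supported invariant measure. A.~Brown, F.~Rodriguez Hertz and Z.~Wang (\cite{brhw}, see also the survey \cite{sp}) proved two theorems without any measure. They consider an action which lifts to the universal cover, of a lattice in a group \emph{all of whose non-compact simple factors have real rank at least two}. If the linear data contain a hyperbolic element, then a finite index subgroup is semiconjugate to its linear data (\cite[Theorem 1.3]{brhw}). If the action is smooth and Anosov, the semiconjugacy is a diffeomorphism (\cite[Theorem 1.7]{brhw}). Recently, H.~Lee and A.~Maldonado (\cite{lm}) classified the volume preserving Anosov actions of lattices in higher rank simple groups on arbitrary closed manifolds.

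These results leave out some of the most classical examples, such as the action of $\SL_2(\Z[\sqrt2])$ on the $4$-torus. This group is an irreducible lattice in $\SL_2(\R)\times\SL_2(\R)$ and does not have property (T). Moreover, each weight of its $4$-dimensional representation is proportional to a root, so the non-resonance argument of \cite{brhw} does not apply. H.~Lee (\cite{lee}) obtained rigidity theorems for lattices with rank one factors from a cocycle superrigidity theorem, an approach which starts from an invariant probability measure. To our knowledge, the problem without such a measure was open even for $\SL_2(\Z[\sqrt2])$ acting on $\T^4$.

\medskip

In this paper we solve it. Let $\Gamma$ be an irreducible lattice in a connected linear semisimple Lie group without compact factors and with at least two simple factors, of arbitrary ranks. Our main result is Theorem~\ref{main}:
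\begin{quote}
{\em Every $C^\infty$ Anosov action of $\Gamma$ on an infra-nilmanifold is $C^\infty$ conjugate to an action by affine automorphisms.}
\end{quote}
We assume neither an invariant measure nor a lift of the action, and the conclusion holds on all of $\Gamma$. One cannot arrive at this result by extending the semiconjugacy theorem of \cite{brhw}, because that theorem is \emph{false} for $\SL_2(\Z[\sqrt2])$ (Theorem~\ref{counter}). We replace it by the following statement: an action of $\Gamma$ by homeomorphisms which contains one hyperbolic affine automorphism consists entirely of affine automorphisms (Theorem~\ref{top}).

\medskip

Our starting point is the paper \cite{de} of K.~Dekimpe. It shows that a model for a map of an infra-nilmanifold has to be sought among the affine maps, and that a linear model is recovered only afterwards, by moving a fixed point to the origin. We treat group actions in the same way and consider candidate conjugacies only up to a translation. The group always acts on the resulting set, each hyperbolic element has exactly one fixed point there, and the problem is to show that all these fixed points coincide.

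Several other ideas are borrowed. The construction of eigenvectors in an induced space in Proposition~\ref{vanish} is adapted from \cite{brhw}. So is the plan of the last section, which is to produce many Anosov elements and then to apply \cite{pr} and \cite{rhw}. The principle that the first cohomology of an irreducible lattice is carried by the vectors on which the action extends to a factor is due, for unitary representations, to Y.~Shalom (\cite{sh}). The main new points are Proposition~\ref{nofactor}, which excludes such vectors without using an invariant measure, Proposition~\ref{transverse}, where finite orbits replace cocycle superrigidity, and the counterexample.

\section{Infra-nilmanifolds and maps up to a translation}

Let $N$ be a connected, simply connected nilpotent Lie group with Lie algebra $\lien$, and let $\Aff(N)=N\rtimes\Aut(N)$. An infra-nilmanifold is a quotient $\Pi\backslash N$, where $\Pi$ is a torsion free, discrete and uniform subgroup of $N\rtimes F$ for a finite group $F\subseteq\Aut(N)$. The group $\Lambda=\Pi\cap N$ is a lattice of $N$, and it is characteristic and of finite index in $\Pi$. Following \cite{de}, an affine automorphism of $\Pi\backslash N$ is a map induced by an element of $\Aff(N)$ which normalizes $\Pi$. It is hyperbolic if the linear part of this element has no eigenvalue of modulus $1$.

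We write $N=N_1\supseteq N_2\supseteq\cdots$ for the lower central series, $\lien_j$ for the Lie algebra of $N_j$, and $V_j=N_j/N_{j+1}$. An automorphism of $N$ is hyperbolic if and only if it is so on every $V_j$. We will often use the following fact (see \cite[Section 4]{de}).

\begin{lemma}\label{fix}
An affine map of $N$ which does not have $1$ as an eigenvalue has a unique fixed point.
\end{lemma}
The fixed point is found by solving one linear system in each $V_j$. Hence it is rational when the map is.

\medskip

Let a group $\Gamma$ act on $\Pi\backslash N$ by homeomorphisms. Let $\Delta$ be the group of pairs consisting of an element of $\Gamma$ and a lift of its action to $N$. Then $\Delta/\Pi=\Gamma$, the subgroup $\Lambda$ is normal in $\Delta$, and $Q=\Delta/\Lambda$ acts on the nilmanifold $\Lambda\backslash N$. For $\delta\in\Delta$, conjugation by $\delta$ on $\Lambda$ extends to an automorphism $c_\delta$ of $N$, and $\delta(\lambda x)=c_\delta(\lambda)\delta(x)$ for $\lambda\in\Lambda$. The induced representations $\rho_j$ on the $V_j$ factor through $Q$. They are the \emph{linear data} of the action.

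Let $\cH$ be the set of continuous maps $h:N\to N$ with $h(\lambda x)=\lambda h(x)$ for all $\lambda\in\Lambda$. These are the maps $x\mapsto x\exp v(x)$ with $v\in C(\Lambda\backslash N,\lien)$. Each of them induces a map of $\Lambda\backslash N$ homotopic to the identity, so each is surjective. The groups $\Delta$ and $N$ act on $\cH$ by
\[ \delta\cdot h=c_\delta\circ h\circ\delta^{-1},\qquad (hn)(x)=h(x)n .\]
We have $\delta\cdot(hn)=(\delta\cdot h)c_\delta(n)$ and $\lambda\cdot h=h\lambda^{-1}$. Therefore $Q$ acts on the set $\cH/N$ of classes $[h]=hN$, whether or not the original action lifts. Moreover,
\begin{equation}\label{crit}
\delta\mbox{ fixes }[h]\iff h\circ\delta=D\circ h\mbox{ for some }D\in\Aff(N).
\end{equation}
Indeed, if $\delta\cdot h=hn$, take $D(y)=c_\delta(y)n^{-1}$. Conversely, $h\circ\delta=D\circ h$ gives $D\lambda D^{-1}=c_\delta(\lambda)$ for $\lambda\in\Lambda$, so that $D(y)=c_\delta(y)D(1)$.

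Replacing the target $N$ by $N/N_{j+1}$, we get sets $\cH_j$ and $\cH_j/N$ with the same actions. The set $\cH_0$ is a point, and $\cH_j=\cH$ for large $j$. The first half of the next lemma is due to J.~Franks (\cite{fr}).

\begin{lemma}\label{unique}
If $c_\delta$ is hyperbolic, then $\delta$ has exactly one fixed point in each $\cH_j$ and exactly one fixed point in each $\cH_j/N$.
\end{lemma}
\pf The fibres of $\cH_j\to\cH_{j-1}$ are affine spaces over $C(\Lambda\backslash N,V_j)$. On an invariant fibre, the linear part of $\delta$ is $u\mapsto\rho_j(\delta)\circ u\circ\delta^{-1}$. Geometric series on the stable and the unstable subspace show that this operator minus the identity is invertible. The first claim follows by induction. If $\delta\cdot h=hn$, then $\delta$ acts on the class $[h]\cong N/N_{j+1}$ by $y\mapsto nc_\delta(y)$. By Lemma~\ref{fix} this class contains a fixed point of $\delta$, which proves the second claim. \qed

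\begin{remark}\label{normal}\rm
Suppose that a subgroup of $Q$ contains an element with hyperbolic linear data and fixes $[h]$. Then $[h]$ is its only fixed class, so its normalizer fixes $[h]$ too.
\end{remark}

We will also use the theorem of Franks and Manning (\cite{fr,man}) for \emph{nilmanifolds}, where it is not affected by the problems described in \cite{de}. If $\delta$ lifts an Anosov diffeomorphism of $\Lambda\backslash N$, then $c_\delta$ is hyperbolic and the fixed point of $\delta$ in $\cH$ is a homeomorphism.

\section{Irreducible lattices and their abelian subgroups}

By a \emph{lattice in a product} we mean an irreducible lattice in a connected linear semisimple Lie group without compact factors and with $r\geq2$ simple factors. By the arithmeticity theorem (\cite[Chapter IX]{mar}), such a group has a finite index subgroup isomorphic to a torsion free arithmetic subgroup $\Gamma$ of a simply connected $\Q$-simple algebraic group $\bH$. Here
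\[ H=\bH(\R)=G\times K,\qquad G=G_1\times\cdots\times G_r,\]
the $G_j$ are connected, non-compact and simple, and $K$ is compact and connected. We call such a $\Gamma$ \emph{standard}. It is a finitely generated, Zariski dense lattice in $H$, and $\Gamma G$ is dense in $H$. We need three theorems on standard groups.

\begin{description}
\item[(SR)] (\cite[Chapter VIII]{mar}) Every representation $\Gamma\to\GL_d(\R)$ agrees on a finite index subgroup with an algebraic representation of $\bH$ defined over $\R$. In particular it is completely reducible, so $H^1(\Gamma,V)=0$ for every finite dimensional real representation $V$.
\item[(LMR)] (\cite{lmr}) A word metric on $\Gamma$ is Lipschitz equivalent to the restriction of a left invariant Riemannian metric on $H$.
\item[(PR)] (\cite[Theorem 2]{pr}, for the $\Q$-simple group $\bH$) Every finitely generated Zariski dense subsemigroup of $\Gamma$ contains a regular semisimple element whose maximal torus ${\bf T}$ contains a maximal $\R$-split torus and has no $\Q$-subtori other than $1$ and ${\bf T}$.
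\end{description}

\begin{lemma}\label{reduce}
Let a lattice in a product act on $\Pi\backslash N$. Then $Q$ has a normal subgroup of finite index which is isomorphic to a standard group, and on which all $\rho_j$ are restrictions of algebraic representations of $\bH$.
\end{lemma}
\pf The kernel of $\Aut(N)\to\GL(V_1)$ is torsion free, so $\rho_1$ is injective on the finite group $\Pi/\Lambda$. The group $\rho_1(Q)$ preserves a lattice, so it is virtually torsion free. Hence a finite index subgroup of $Q$ meets $\Pi/\Lambda$ trivially, and it embeds with finite index in the acting lattice. Now use (SR) and pass to the normal core. \qed

For the rest of this section, $\Gamma$ is standard and $\gamma_0\in\Gamma$. For a finite set $\Phi\subseteq\Gamma$, we let $S_m(\Phi)$ be the semigroup generated by the elements $\gamma_0^m\eta\gamma_0^m$ with $\eta\in\Phi$.

\begin{lemma}\label{generic}
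Let $\Omega\subseteq\bH$ be a non-empty Zariski open set. There is a finite set $\Phi\subseteq\Gamma\cap\Omega$ such that, for every $m\geq 1$, some $\gamma\in S_m(\Phi)$ lies in a free abelian group $Z\subseteq\Gamma$ of finite rank at least $2$ with the following properties.
\begin{enumerate}
\item For each $j$, there is a sequence of distinct elements of $Z$ tending to $1$ in $H/G_j$.
\item If $\pi$ is an algebraic representation of $\bH$ and $\pi(\gamma)$ is hyperbolic, then no $\pi(\delta)$ with $1\neq\delta\in Z$ has a root of unity as an eigenvalue.
\end{enumerate}
\end{lemma}
\pf Let $s_1,\ldots,s_l$ generate $\Gamma$. Choose $\eta\in\Gamma$ such that $\Phi=\{\eta,s_1\eta,\ldots,s_l\eta\}$ lies in $\Omega$. The Zariski closure of $S_m(\Phi)$ is a group containing all $\gamma_0^ms_i\gamma_0^{-m}$, so it is $\bH$. Take $\gamma\in S_m(\Phi)$ and ${\bf T}$ as in (PR), and put $Z=\Gamma\cap{\bf T}$. Since $\dim{\bf T}\geq2$, the torus is $\Q$-anisotropic. So $Z$ is a uniform lattice in ${\bf T}(\R)$, of rank ${\rm rank}_\R\bH\geq2$.

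The group ${\bf T}(\R)\cap G_j$ is not compact and stays at bounded distance from $Z$. Hence infinitely many elements of $Z$ have their image in a compact subset of $H/G_j$. Suitable quotients of these elements give 1.

The eigenvalues in 2.\ are values $\chi(\delta)$ of non-trivial characters $\chi$ of ${\bf T}$. If $\chi(\delta^k)=1$ with $k\geq1$, then the identity component of the Zariski closure of $\langle\delta^k\rangle$ is a proper $\Q$-subtorus. It is therefore trivial, and so $\delta=1$. \qed

By W.~Parry's criterion (\cite{pa}), an automorphism of $\Lambda\backslash N$ is ergodic if it has no root of unity as an eigenvalue on $V_1$. This is how 2.\ will be used.

\begin{lemma}\label{cones}
Let $\Gamma$ act by automorphisms on a vector bundle over a compact space. Assume that $\gamma_0$ is uniformly hyperbolic with splitting $E^u\oplus E^s$, and that $\eta E^u\cap E^s=0$ in every fibre for all $\eta\in\Phi$. Then, for large $m$, all elements of $S_m(\Phi)$ are uniformly hyperbolic.
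\end{lemma}
\pf By compactness, each $\eta\in\Phi$ maps a sufficiently thin cone around $E^u$ into a fixed cone $\{|v^s|\leq C|v^u|\}$. So for large $m$, each $\gamma_0^m\eta\gamma_0^m$ maps the cone $\{|v^s|\leq|v^u|\}$ into $\{|v^s|\leq\frac12|v^u|\}$ and at least doubles the length of its vectors. Since $\eta^{-1}E^s\cap E^u=0$, the inverses do the same with $s$ and $u$ interchanged. These properties pass to products, and the usual cone criterion applies. \qed

\section{An action not semiconjugate to an affine action}

Before proving rigidity, we show that hyperbolic linear data alone do not suffice when there are factors of rank one.

Let $\cO=\Z[\sqrt2]$ and $\Gamma=\SL_2(\cO)$, and let $\gamma'$ denote the Galois conjugate of $\gamma$. Left multiplication by $(\gamma,\gamma')$ defines actions on $\R^4=\R^2\oplus\R^2$ and on $\R^8=M_2(\R)\oplus M_2(\R)$. They preserve the lattices $\cO^2$ and $M_2(\cO)$, and so give actions on tori $\T^4$ and $\T^8$. The element ${\rm diag}(\sqrt2+1,\sqrt2-1)$ is hyperbolic on both.

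We first modify $\T^8$ by a variant of the blow-up of Katok and Lewis (\cite{kl}). Let $|\cdot|$ be the Euclidean norm. For $s\in[0,1]$, the formula
\[ \gamma *_s(m,m')=\Bigl(\gamma m,\ \bigl(|m'|/|\gamma'm'|\bigr)^s\gamma'm'\Bigr) \]
defines a continuous action on $\R^8$ which commutes with positive scalars. It therefore induces an action on the sphere $S^7$ of rays. For $s=0$ it is the linear action, and for $s=1$ it preserves both $\det m$ and $|m'|$.

Replace the origin of $\T^8$ by $S^7$. Attach a collar $S^7\times[0,1]$, on whose level $s$ we act by $*_s$. Close it off with the radial compactification of $(\R^8,*_1)$. We obtain an action of $\Gamma$ on a space $Y$ homeomorphic to $\T^8$, which contains $(\R^8,*_1)$ as an open invariant subset. Its linear data are those of $\T^8$.

Choose a continuous, compactly supported function $\psi$ on $\R$ with $\psi(0)=\psi(1)=1$. Put $\varphi(m)=|me_1|^2/|m|^2$ for $m\neq0$, and define a continuous map $f:\R^8\to\R^2\oplus0\subseteq\R^4$ by
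\[ f(m,m')=\psi(\det m)\,\psi(|m'|)\,\varphi(m)\,me_1,\qquad f(0,m')=0 .\]
For $y=(m,m')$, let
\[ \beta(\gamma,y)=f(\gamma*_1y)-\gamma f(y)=\psi(\det m)\,\psi(|m'|)\,\bigl(\varphi(\gamma m)-\varphi(m)\bigr)\gamma me_1 .\]
For fixed $\gamma$, this tends to $0$ as $y\to\infty$. Indeed, we may assume that $m'$ and $\det m$ stay bounded. Then $m$ is within $O(|m|^{-1})$ of a matrix $m_0$ of rank one, and $\varphi(\gamma m_0)=\varphi(m_0)$. As $\varphi$ is smooth and homogeneous of degree $0$, we get $\varphi(\gamma m)-\varphi(m)=O(|m|^{-2})$.

So $\beta$ extends by zero to a continuous map on $\Gamma\times Y$, which satisfies $\beta(\gamma\delta,y)=\beta(\gamma,\delta y)+\gamma\beta(\delta,y)$. Hence
\[ \gamma(y,z)=(\gamma y,\ \gamma z+\beta(\gamma,y)) \]
is an action on $Y\times\T^4\cong\T^{12}$.

\begin{theorem}\label{counter}
This action of $\SL_2(\Z[\sqrt2])$ on $\T^{12}$ lifts to the universal cover, and its linear data contain a hyperbolic element. Its restriction to a finite index subgroup is never semiconjugate to an affine action by a map homotopic to the identity.
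\end{theorem}
\pf The point $(0,0)\in\R^8\times\T^4$ is fixed, so the action lifts. The linear data are those of $\T^8\times\T^4$.

Suppose that a semiconjugacy exists for a finite index subgroup $\Gamma_1$. Its $\T^4$-component is $z+b(y,z)$ for a continuous map $b:Y\times\T^4\to\R^4$. By connectedness,
\[ \beta(\gamma,y)+b(\gamma(y,z))-\gamma b(y,z) \]
is a constant $\tau(\gamma)$ for each $\gamma\in\Gamma_1$. Average over $z$ and project to the first summand $\R^2$. This gives a continuous, hence bounded, map $\bar b:Y\to\R^2$ with
\[ \beta(\gamma,y)=\gamma\bar b(y)-\bar b(\gamma y)+\bar\tau(\gamma).\]
After subtracting a constant we have $\bar b(0)=0$, and then $y=0$ shows that $\bar\tau=0$. Thus $f+\bar b$ is $\Gamma_1$-equivariant on $\R^8$.

The group $\Gamma_1$ is dense in the first factor $\SL_2(\R)$. So there is a vector $v$ with $(f+\bar b)(k,0)=kv$ for all $k\in\SL_2(\R)$. In other words, $\varphi(k)ke_1-kv$ is bounded on $\SL_2(\R)$. Take
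\[ k=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix}\begin{pmatrix}\cos\theta&\sin\theta\\-\sin\theta&\cos\theta\end{pmatrix} \]
and let $t\to\infty$. Then $\varphi(k)\to\cos^2\theta$, and the first coordinate gives $\cos^3\theta=v_1\cos\theta+v_2\sin\theta$ for all $\theta$. This is impossible. \qed

\section{Actions containing a hyperbolic affine automorphism}

The example above was built from an invariant set on which the lattice acts through a single factor. We now show that, in the presence of a hyperbolic affine automorphism, no non-constant continuous function transforms in this way, and that this is the only obstruction.

In Lemma~\ref{close} and Proposition~\ref{nofactor}, a standard group $\Gamma$ acts by homeomorphisms on a nilmanifold $M=\Lambda\backslash N$, and the $\rho_j$ are algebraic. We assume that $\gamma_0\in\Gamma$ has a lift which is a hyperbolic automorphism $A$ of $N$. Superscripts $u$ and $s$ refer to the splitting determined by $A$. We give $N$ a left invariant Riemannian metric.

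\begin{lemma}\label{close}
Let $\Phi\subseteq\Gamma$ be finite, with $\rho_j(\eta)V_j^u\cap V_j^s=0$ for all $j$ and all $\eta\in\Phi$. Let $\varepsilon>0$. If $m$ is large, then every $\gamma\in S_m(\Phi)$ has a lift $\delta$ with $c_\delta$ hyperbolic, whose fixed point $h\in\cH$ satisfies $d(h(x),x)<\varepsilon$ for all $x$.
\end{lemma}
\pf Hyperbolicity follows from Lemma~\ref{cones}. Fix a lift of each $\eta\in\Phi$ and write it as $\eta(x)=c_\eta(x)u_\eta(x)$. The map $u_\eta$ is $\Lambda$-invariant, hence bounded. The element $\gamma$ has a lift $\delta=s_l\cdots s_1$ with $s_k=A^m\eta_kA^m$.

Let $h_1=h$ and $h_{k+1}=s_k\cdot h_k$, so that $h_{l+1}=h_1$. Write $h_k(x)=x\exp v_k(x)$. Substituting in $h_{k+1}(s_kx)=c_{s_k}(h_k(x))$ and applying $A^{-m}$, we find
\begin{equation}\label{step}
u_{\eta_k}(A^mx)\,\exp R=\exp(c_{\eta_k}P),\qquad\mbox{where }P=A^mv_k(x),\quad R=A^{-m}v_{k+1}(s_kx).
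\end{equation}

Let $|\cdot|_j$ be a norm on $\lien/\lien_{j+1}$, and put
\[ \mu_j=\max_{k,x}\bigl(|A^mv_k(x)|_j+|A^{-m}v_k(x)|_j\bigr). \]
Below, $C$ denotes constants independent of $m$ and $\gamma$. By hyperbolicity there is a $\theta<1$ such that
\begin{equation}\label{small}
|v_k(x)|_j,\ |P^s|_j,\ |R^u|_j\ \leq\ C\theta^m\mu_j .
\end{equation}
We claim that $\mu_j\leq C$ for large $m$. We have $\mu_0=0$, so assume that $\mu_{j-1}\leq C$. Modulo $\lien_{j+1}$, the brackets in the Baker--Campbell--Hausdorff expansion of (\ref{step}) depend on $R$ only modulo $\lien_j$. Therefore $|c_{\eta_k}P-R|_j\leq C$.

The hypothesis on $\Phi$ implies that $c_{\eta_k}\lien^u$ and $\lien^s$ intersect trivially in $\lien/\lien_{j+1}$, as one sees by looking at the leading term of a vector in the intersection. Hence
\[ |P^u|_j+|R^s|_j\leq C|c_{\eta_k}P^u-R^s|_j\leq C+C\theta^m\mu_j .\]
When $(k,x)$ runs through all pairs, with $k$ taken modulo $l$, so does $(k+1,s_kx)$. Thus $\mu_j\leq C+C\theta^m\mu_j$, which proves the claim. Now (\ref{small}) gives $|v_1|\leq C\theta^m$. \qed

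Let $\Gamma$ act isometrically on a Banach space $B$. We say that $b\in B$ is \emph{$j$-continuous} if $\delta_nb\to b$ for every sequence $\delta_n\in\Gamma$ tending to $1$ in $H/G_j$.

\begin{proposition}\label{nofactor}
For every $j$, the only $j$-continuous vector of $B=C(M)/\R$ is $0$.
\end{proposition}
\pf Let $\varphi\in C(M)$ represent a $j$-continuous vector. For $\delta\in\Gamma$, the function $\varphi\circ\delta-\varphi$ is $\leq0$ at a maximum of $\varphi$ and $\geq0$ at a minimum. So its supremum norm is at most its oscillation. It follows that $\varphi\circ\delta_n\to\varphi$ uniformly whenever $\delta_n\to1$ in $H/G_j$.

Let $\varepsilon>0$. The transversality condition of Lemma~\ref{close} defines a Zariski open set containing $1$. By Lemmas~\ref{generic} and~\ref{close}, we find $\gamma\in Z$ and $h\in\cH$ as in those lemmas, with $h$ within $\varepsilon$ of the identity. We also write $h$ for the induced map of $M$.

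By Remark~\ref{normal}, the group $Z$ fixes $[h]$. So by (\ref{crit}) there is an affine action $\delta\mapsto\bar\delta$ of $Z$ on $M$ with $h\circ\delta=\bar\delta\circ h$. The map $\bar\gamma$ is a hyperbolic automorphism. Its finitely many fixed points are permuted by $Z$ and include the base point. Hence a finite index subgroup $Z'\subseteq Z$ acts by automorphisms.

All non-trivial elements of $Z'$ are ergodic, by Lemma~\ref{generic}. An action of $\Z^k$ by nilmanifold automorphisms with this property is mixing (\cite[Theorem 1.1]{gs}). Taking a fixed power of the sequence in Lemma~\ref{generic}, we get distinct $\delta_n\in Z'$ tending to $1$ in $H/G_j$.

Let $x_1,x_2\in M$. By mixing, for large $n$ there is a point $y$ with $d(y,x_1)<\varepsilon$ and $d(\bar\delta_ny,x_2)<\varepsilon$. Choose $x$ with $h(x)=y$. Then $h(\delta_nx)=\bar\delta_ny$, so for large $n$
\[ d(x,x_1)<2\varepsilon,\qquad d(\delta_nx,x_2)<2\varepsilon,\qquad|\varphi(\delta_nx)-\varphi(x)|<\varepsilon .\]
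Letting $\varepsilon\to0$, we get $\varphi(x_1)=\varphi(x_2)$. \qed

\begin{proposition}\label{vanish}
Let a standard group $\Gamma$ act by linear isometries on a separable Banach space $B$ which, for every $j$, has no non-zero $j$-continuous vector. Let $V$ be a finite dimensional continuous real representation of $H$ without non-zero $G$-fixed vectors. Then $H^1(\Gamma,B\otimes V)=0$.
\end{proposition}
\pf We may assume that $V$ is irreducible. Put $W=V^*$. A cohomology class corresponds to an extension
\[ 0\to B\to E\stackrel{p}{\to}W\to0 \]
of Banach spaces on which $\Gamma$ acts by bounded operators. We must find an equivariant section.

Let $\cE$ be the space of measurable maps $f:H\to E$, up to null sets, such that $f(\gamma g)=\gamma f(g)$ for $\gamma\in\Gamma$, and $pf(g)=gw$ for some vector $w=q(f)\in W$. The group $H$ acts on $\cE$ by $(R_hf)(g)=f(gh)$, and $q$ is equivariant. The kernel $\cB$ of $q$ consists of the $B$-valued maps. For $b\in\cB$, the norm $\|b\|$ is a function on the probability space $\Gamma\backslash H$.

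\medskip
\emph{Step 1. Let $a\in H$ and $w\in W$ satisfy $aw=tw$ with $t>1$. Then there is a unique $f\in\cE$ with $q(f)=w$ and $R_af=tf$.}

If $b\in\cB$ and $R_ab=tb$, then $\|b\|$ and $t\|b\|$ have the same distribution, so $b=0$. This proves uniqueness.

For existence, let $u(g)$ be the distance from $g$ to $\Gamma$. Choose a $\Gamma$-equivariant Borel map $g\mapsto\gamma(g)\in\Gamma$ with $d(\gamma(g),g)\leq u(g)+1$, and a linear section $\sigma:W\to E$. Put
\[ f_0(g)=\gamma(g)\,\sigma(\gamma(g)^{-1}gw),\qquad b=t^{-1}R_af_0-f_0\in\cB .\]
By (LMR), the word length of $\gamma(g)^{-1}\gamma(ga)$ is at most $C(1+u(g)+u(ga))$. Since $\|b(g)\|=\|\gamma(g)^{-1}b(g)\|$, we obtain
\[ \|b(g)\|\leq\exp\bigl(C'(1+u(g)+u(ga))\bigr).\]
The function $u(ga)-u(g)$ on $\Gamma\backslash H$ is bounded. So $u(ga^n)/n$ converges almost everywhere, by Birkhoff's theorem. It converges to $0$ in measure, so the limit is $0$. Hence the series
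\[ f=f_0+\sum_{n\geq0}t^{-n}R_a^nb \]
converges almost everywhere, and $t^{-1}R_af=f$.

\medskip
\emph{Step 2. The only $G_j$-fixed vector of $\cB$ is $0$.}

Such a vector is a $\Gamma$-equivariant measurable map $b:H/G_j\to B$. Replacing $b$ by $0$ where $\|b\|$ exceeds a given bound, we may assume that $b$ is bounded. Its right convolution with a compactly supported continuous function is continuous and equivariant. The values of such a map are $j$-continuous, so they vanish. Hence $b=0$.

\medskip
\emph{Step 3. There is a finite dimensional $H$-invariant subspace $\cE_0\subseteq\cE$ with $q(\cE_0)=W$.}

For each $i$, choose $a_i\neq1$ in the identity component of an $\R$-split torus of $G_i$. It has an eigenvalue $>1$ in every non-trivial finite dimensional representation of $G_i$.

Suppose first that some $G_j$ acts trivially on $W$. Some other factor $G_i$ does not. Let $w$ be an eigenvector of $a_i$ with eigenvalue $>1$, and let $f$ be given by Step 1. By uniqueness, $f$ is fixed by $G_j$. Hence so is the span $\cE_0$ of the $H$-orbit of $f$. By Step 2, $q$ is injective on $\cE_0$.

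Otherwise, no $G_i$ has a non-zero fixed vector in $W$. We can then find $w\neq0$ with $a_1w=t_1w$ and $a_2w=t_2w$, where $t_1,t_2>1$. Let $f$ be given by Step 1 for $a_1$. By uniqueness, $R_{a_2}f=t_2f$. For $i=1,2$, the $t_i$-eigenspace of $R_{a_i}$ in $\cE$ embeds in $W$ and is invariant under the centralizer of $a_i$. Therefore the orbits of $f$ under the commuting groups $G_1$ and $G_2\times\cdots\times G_r\times K$ span finite dimensional spaces. The span $\cE_0$ of the $H$-orbit of $f$ is a quotient of their tensor product.

In both cases $q(\cE_0)=W$, because $W$ is irreducible.

\medskip
\emph{Step 4.} Translation is continuous for local convergence in measure, so the representation of $H$ on $\cE_0$ is continuous. By complete reducibility, $q$ has an $H$-equivariant section. We view it as a measurable map $J:H\to{\rm Hom}(W,E)$. For every $h\in H$ we have $J(gh)=J(g)\circ h$ almost everywhere. So $J(g)\circ g^{-1}$ is almost everywhere equal to a constant $J_0$. The relations $pJ(g)=g$ and $J(\gamma g)=\gamma J(g)$ say that $J_0$ is a $\Gamma$-equivariant section of $p$. \qed

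\begin{theorem}\label{top}
Let a lattice in a product act by homeomorphisms on an infra-nilmanifold. If one element acts as a hyperbolic affine automorphism, then every element acts as an affine automorphism.
\end{theorem}
\pf By (\ref{crit}), we have to show that $Q$ fixes $[{\rm id}]$. By Lemma~\ref{reduce} and Remark~\ref{normal}, it is enough to do so for a standard group $\Gamma$ acting on $M=\Lambda\backslash N$, with algebraic linear data, in which some $\gamma_0$ has a hyperbolic affine lift. This lift has a fixed point. Right translations of $N$ are affine and commute with $\Lambda$. After conjugating by one of them, we may assume that the lift is an automorphism. So Proposition~\ref{nofactor} applies.

We show by induction that $\Gamma$ fixes the class of ${\rm id}$ in $\cH_j/N$. Assume this for $j-1$. The fibre of $\cH_j/N\to\cH_{j-1}/N$ over that class is then $\Gamma$-invariant. As $V_j$ is central in $N/N_{j+1}$, this fibre is an affine space over
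\[ C(M,V_j)/V_j=\bigl(C(M)/\R\bigr)\otimes V_j, \]
and $\Gamma$ acts on it affinely, with the natural linear part.

The $G$-fixed vectors of $V_j$ form a subrepresentation on which $H$ acts through $K$. It is zero, since $\rho_j(\gamma_0)$ is hyperbolic. By Propositions~\ref{nofactor} and~\ref{vanish}, $\Gamma$ has a fixed point in the fibre. This point is fixed by $\gamma_0$, so by Lemma~\ref{unique} it is the class of ${\rm id}$. \qed

\section{A smooth conjugacy for Anosov actions}

Theorem~\ref{top} will provide a topological conjugacy. To prove that it is smooth, we need an Anosov element inside a large abelian subgroup. The given element need not be of this kind: the centralizer of ${\rm diag}(\sqrt2+1,\sqrt2-1)$ in $\SL_2(\Z[\sqrt2])$ is virtually cyclic. We will find better elements by looking at finite orbits.

\begin{lemma}\label{finite}
Every affine action of a standard group on a nilmanifold has a finite orbit.
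\end{lemma}
\pf On a torus, the action has the form $x\mapsto\rho(\gamma)x+\tau(\gamma)$ for a cocycle $\tau\in Z^1(\Gamma,\T^d)$. As $\Gamma$ is finitely generated, this group of cocycles is a compact abelian Lie group. Its identity component is the image of $Z^1(\Gamma,\R^d)$, which consists of coboundaries by (SR). So $k\tau(\gamma)=y-\rho(\gamma)y$ for some $k\geq1$ and $y\in\T^d$. The finite set $\{x\mid kx=y\}$ is then invariant.

In general, the last non-trivial $N_j$ makes the nilmanifold into a torus bundle over a nilmanifold of smaller class. By induction, a finite index subgroup preserves a fibre, and it acts affinely on that torus. \qed

\begin{lemma}\label{orbits}
Let $\Gamma$ be standard, and let $\rho:H\to\Aut(N)$ be a continuous homomorphism such that $\rho(\Gamma)$ preserves $\Lambda$ and contains a hyperbolic element $\rho(\gamma_0)$. Then the points with finite orbit are dense in every $\Gamma$-orbit closure in $M=\Lambda\backslash N$.
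\end{lemma}
\pf The space $X=(\Lambda\rtimes\Gamma)\backslash(N\rtimes H)$ fibres over $\Gamma\backslash H$, and we identify $M$ with the fibre over the trivial coset. For $x=\Lambda n\in M$ we have $\overline{\rho(\Gamma)x}=\overline{xH}\cap M$.

The group $G$ is generated by unipotent one-parameter subgroups. By M.~Ratner's theorem (\cite{rat}), $\overline{xG}=xL$ for a closed connected subgroup $L\supseteq G$ in which the stabilizer $L_x$ is a lattice. As $M$ is compact and $\Gamma G$ is dense, $L$ projects onto $H$. By complete reducibility, the $G$-fixed vectors of ${\rm Lie}(L)$ project onto ${\rm Lie}(K)$. There are no non-zero $G$-fixed vectors in $\lien$, so $K\subseteq L$. Hence $L=N'\rtimes H$ for a connected subgroup $N'\subseteq N$, and $\overline{xH}=xL$.

The image of $L_x$ in $H$ lies in $\Gamma$, so it is discrete. It follows that $L_x\cap N'$ is a lattice in $N'$ and that this image has finite index in $\Gamma$ (see \cite[Chapter I]{rag}). Thus $\overline{\rho(\Gamma)x}$ is a finite union of $\rho(\Gamma)$-translates of the compact set $\Lambda nN'$, and $nN'n^{-1}$ is a rational subgroup of $N$.

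Some power $A$ of $\rho(\gamma_0)$ preserves $\Lambda nN'$, say $A(n)=\lambda nn_0$ with $\lambda\in\Lambda$ and $n_0\in N'$. Let $n'$ be the fixed point of $y\mapsto n_0A(y)$ in $N'$. Then $nn'$ is the fixed point of the rational affine map $y\mapsto\lambda^{-1}A(y)$, so it is rational. Rational points are therefore dense in $nN'=(nN'n^{-1})nn'$. Finally, a rational point of $M$ has a finite orbit under $\Aut(\Lambda)$, because automorphisms of $\Lambda$ do not increase denominators. \qed

The next proof uses the local closedness of algebraic orbits, a device familiar from topological superrigidity (\cite{fl}).

\begin{proposition}\label{transverse}
Let $\alpha$ be a $C^1$ action of a standard group $\Gamma$ on a compact manifold $M$, such that the points with finite orbit are dense in every orbit closure. Let $\alpha(\gamma_0)$ be Anosov, with splitting $E^u\oplus E^s$. Then there is a non-empty Zariski open set $\Omega\subseteq\bH$ such that $D\alpha(\eta)E^u\cap E^s=0$ at every point of $M$, for all $\eta\in\Gamma\cap\Omega$.
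\end{proposition}
\pf Let $d=\dim M$. Up to isomorphism, there are finitely many algebraic representations $\pi$ of $H$ on $\R^d$ for which $\pi(\gamma_0)$ is hyperbolic. Let $U_\pi^u$ and $U_\pi^s$ be the unstable and stable subspaces of $\pi(\gamma_0)$. Let $\Omega$ be the set of $g$ with $\pi(g)U^u_\pi\cap U^s_\pi=0$ for all these $\pi$. It is Zariski open and contains $1$.

For $\eta\in\Gamma$ and $*\in\{u,s\}$, put $E^*_\eta=D\alpha(\eta)E^*$. These are the continuous invariant bundles of $\alpha(\eta\gamma_0\eta^{-1})$. Let $M_\pi$ be the set of points $x$ for which there is a linear isomorphism $\psi:\R^d\to T_xM$ with
\[ E^*_\eta(x)=\psi\,\pi(\eta)U^*_\pi\qquad\mbox{for all }\eta\in\Gamma\mbox{ and }*\in\{u,s\}. \]
It suffices to prove that the sets $M_\pi$ cover $M$. We make three observations.

First, $M_\pi$ is invariant: at the point $\alpha(\gamma)x$ one can use $D_x\alpha(\gamma)\,\psi\,\pi(\gamma)^{-1}$.

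Secondly, every point $x$ with finite orbit lies in some $M_\pi$. Indeed, by (SR), the derivative at $x$ agrees with an algebraic representation $\pi$ on a finite index subgroup of the stabilizer. This subgroup contains a positive power of each $\eta\gamma_0\eta^{-1}$. The unstable and stable subspaces of this power are $E_\eta^*(x)$, and they are also $\pi(\eta)U^*_\pi$.

Thirdly, $M_\pi$ is open in its closure. To see this, let $P\subseteq\GL_d(\R)$ be the common stabilizer of all subspaces $\pi(\eta)U_\pi^*$. By the Noetherian property, $P$ is already the stabilizer of those with $\eta$ in a finite set $\Phi_0$. The $\GL_d(\R)$-orbit $O$ of this finite tuple in a product of Grassmannians is open in its closure and homeomorphic to $\GL_d(\R)/P$ (\cite[Theorems 3.1.3 and 2.1.14]{zi}).

In a local trivialization of $TM$, the tuple $e(x)=(E^*_\eta(x))_{\eta\in\Phi_0}$ is continuous in $x$, and it maps $\overline{M_\pi}$ into $\overline O$. Suppose that $x_n\in M_\pi$, $x_n\to x$ and $e(x)\in O$. Then the cosets $\psi_nP$ corresponding to the $x_n$ converge, so we can choose the $\psi_n$ to converge in $\GL_d(\R)$. By continuity of each $E^*_\eta$, their limit shows that $x\in M_\pi$. Thus $M_\pi=\overline{M_\pi}\cap e^{-1}(O)$, which is open in $\overline{M_\pi}$.

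Now let $x\in M$ be arbitrary, with orbit closure $Y$. By the second observation, $Y$ is the union of the finitely many closed invariant sets $\overline{Y\cap M_\pi}$. One of them contains $x$, and hence equals $Y$. For this $\pi$, the set $Y\cap M_\pi$ is non-empty, invariant and open in $Y$. It therefore meets the orbit of $x$, and so it contains $x$. \qed

The last ingredient is the theorem of Rodriguez Hertz and Wang (\cite{rhw}), which we use in the following form. Let a $C^\infty$ action of $\Z^k$, $k\geq2$, on a nilmanifold contain an Anosov diffeomorphism. Suppose that a homeomorphism $h$, homotopic to the identity, conjugates it to an action by automorphisms in which every non-trivial element is ergodic (so that there is no rank one factor). Then $h$ is a $C^\infty$ diffeomorphism.

\begin{theorem}\label{main}
Let $\Gamma$ be an irreducible lattice in a connected linear semisimple Lie group without compact factors and with at least two simple factors. Let $\alpha$ be a $C^\infty$ action of $\Gamma$ on an infra-nilmanifold $\Pi\backslash N$, and assume that some $\alpha(\gamma)$ is an Anosov diffeomorphism. Then there is a $C^\infty$ diffeomorphism of $\Pi\backslash N$, homotopic to the identity, which conjugates $\alpha$ to an action of $\Gamma$ by affine automorphisms.
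\end{theorem}
\pf Let $\Gamma_1\subseteq Q$ be given by Lemma~\ref{reduce}. It acts smoothly on $M=\Lambda\backslash N$ and contains an Anosov element $\gamma_0$. By the theorem of Franks and Manning, there is a homeomorphism $h\in\cH$ which conjugates $\gamma_0$ to a hyperbolic automorphism. By Theorem~\ref{top}, it conjugates the whole action of $\Gamma_1$ to an affine action. So $\Gamma_1$ fixes $[h]$, and by Remark~\ref{normal} so does $Q$.

We now show that $h$ is a diffeomorphism. For this we are free to compose $h$ with a right translation, to replace $\Gamma_1$ by a finite index subgroup, and to replace $\gamma_0$ by a power. By Lemma~\ref{finite} we may assume that the affine action fixes the base point, so that it is an action by automorphisms. By (SR) and Zariski density, we may assume that it extends to a homomorphism $H\to\Aut(N)$.

Lemma~\ref{orbits} shows that the smooth action of $\Gamma_1$ on $M$ satisfies the hypothesis of Proposition~\ref{transverse}. Take $\Omega$ from that proposition and $\Phi$ from Lemma~\ref{generic}. By Lemma~\ref{cones}, applied to $TM$, all elements of $S_m(\Phi)$ are Anosov when $m$ is large. So the group $Z$ of Lemma~\ref{generic} contains an Anosov element $\gamma\in S_m(\Phi)$. Since $\rho_1(\gamma)$ is hyperbolic, all non-trivial elements of $Z$ act on the linear side by ergodic automorphisms. By the theorem of Rodriguez Hertz and Wang, $h$ is a $C^\infty$ diffeomorphism.

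It remains to descend to $\Pi\backslash N$, and here we use the freedom of translation once more. Every $\omega\in\Pi$ is an affine map, so $\omega(y)=c_\omega(y)\omega(1)$. Hence
\[ \omega\circ(hn)\circ\omega^{-1}=(\omega\cdot h)\,c_\omega(n)\,\omega(1)\in[h]\qquad\mbox{for all }n\in N. \]
This defines an affine action of the finite group $\Pi/\Lambda$ on $[h]\cong N$. Averaging successively in $V_1,V_2,\ldots$ produces a fixed point $hn$. The diffeomorphism $hn$ commutes with $\Pi$, so it induces a diffeomorphism of $\Pi\backslash N$ homotopic to the identity. By (\ref{crit}), it conjugates every element of $\Delta$ to an affine map, which normalizes $\Pi$. \qed

In particular, every such action preserves a smooth volume and has a finite orbit. The theorem applies to $\SL_2(\cO_k)$ for every number field $k$ other than $\Q$ and the imaginary quadratic fields. It also applies to all cocompact irreducible lattices in products of at least two copies of $\SL_2(\R)$ and $\SL_2({\mathbb C})$.

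\medskip

Our proof uses from the start that the manifold is an infra-nilmanifold, and it says nothing about Anosov actions on other manifolds. Also, the action of Theorem~\ref{counter} is only continuous, which leaves the following question.

\begin{question}
Is there a $C^\infty$ action of $\SL_2(\Z[\sqrt2])$ on a torus, with a hyperbolic element in its linear data, which is not semiconjugate to an affine action by a map homotopic to the identity?
\end{question}

In summary, factors of rank one do destroy the rigidity that comes from homotopy data alone, but a single Anosov diffeomorphism in the action restores it completely.

\begin{thebibliography}{99}
\bibitem{brhw} A.~Brown, F.~Rodriguez Hertz and Z.~Wang, Global smooth and topological rigidity of hyperbolic lattice actions, Ann. of Math. 186 (2017), 913--972.
\bibitem{de} K.~Dekimpe, What an infra-nilmanifold endomorphism really should be\ldots, Topol. Methods Nonlinear Anal. 40 (2012), 111--136.
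\bibitem{fl} R.~Feres and F.~Labourie, Topological superrigidity and Anosov actions of lattices, Ann. Sci. \'Ecole Norm. Sup. 31 (1998), 599--629.
\bibitem{fi} D.~Fisher, Groups acting on manifolds: around the Zimmer program, in: Geometry, rigidity, and group actions, Univ. Chicago Press, 2011, 72--157.
\bibitem{fr} J.~Franks, Anosov diffeomorphisms, Proc. Sympos. Pure Math. 14 (1970), 61--93.
\bibitem{gs} A.~Gorodnik and R.~Spatzier, Mixing properties of commuting nilmanifold automorphisms, Acta Math. 215 (2015), 127--159.
\bibitem{hu} S.~Hurder, Rigidity for Anosov actions of higher rank lattices, Ann. of Math. 135 (1992), 361--410.
\bibitem{kl} A.~Katok and J.~Lewis, Global rigidity results for lattice actions on tori and new examples of volume-preserving actions, Israel J. Math. 93 (1996), 253--280.
\bibitem{klz} A.~Katok, J.~Lewis and R.~Zimmer, Cocycle superrigidity and rigidity for lattice actions on tori, Topology 35 (1996), 27--38.
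\bibitem{lee} H.~Lee, Rigidity theorems for higher rank lattice actions, arXiv:2002.02485.
\bibitem{lm} H.~Lee and A.~Maldonado, On the classification of volume-preserving Anosov actions by higher-rank lattices, arXiv:2611.36597.
\bibitem{lmr} A.~Lubotzky, S.~Mozes and M.S.~Raghunathan, The word and Riemannian metrics on lattices of semisimple groups, Publ. Math. IH\'ES 91 (2000), 5--53.
\bibitem{man} A.~Manning, There are no new Anosov diffeomorphisms on tori, Amer. J. Math. 96 (1974), 422--429.
\bibitem{mar} G.A.~Margulis, Discrete subgroups of semisimple Lie groups, Springer, 1991.
\bibitem{mq} G.A.~Margulis and N.~Qian, Rigidity of weakly hyperbolic actions of higher real rank semisimple Lie groups and their lattices, Ergodic Theory Dynam. Systems 21 (2001), 121--164.
\bibitem{pa} W.~Parry, Ergodic properties of affine transformations and flows on nilmanifolds, Amer. J. Math. 91 (1969), 757--771.
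\bibitem{pr} G.~Prasad and A.S.~Rapinchuk, Existence of irreducible $\R$-regular elements in Zariski-dense subgroups, Math. Res. Lett. 10 (2003), 21--32.
\bibitem{rag} M.S.~Raghunathan, Discrete subgroups of Lie groups, Springer, 1972.
\bibitem{rat} M.~Ratner, Raghunathan's topological conjecture and distributions of unipotent flows, Duke Math. J. 63 (1991), 235--280.
\bibitem{rhw} F.~Rodriguez Hertz and Z.~Wang, Global rigidity of higher rank abelian Anosov algebraic actions, Invent. Math. 198 (2014), 165--209.
\bibitem{sh} Y.~Shalom, Rigidity of commensurators and irreducible lattices, Invent. Math. 141 (2000), 1--54.
\bibitem{sp} R.~Spatzier, On the work of Zhiren Wang on rigidity in dynamics, arXiv:2512.24444.
\bibitem{zi} R.J.~Zimmer, Ergodic theory and semisimple groups, Birkh\"auser, 1984.
\end{thebibliography}
\end{document}
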